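\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{plain}
\newtheorem*{introA}{Theorem~\ref{thm:main}}
\newtheorem*{introB}{Theorem~\ref{thm:summand}}
\newtheorem*{introC}{Theorem~\ref{thm:growth}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HC}{\Theta^3_{\Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\CS}{\operatorname{CS}}

\title{On the volume of homology cobordism classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

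\begin{document}

\begin{abstract}
We prove that the homology cobordism group is not generated by homology spheres of bounded simplicial volume: for any bound, the quotient by the subgroup they generate contains $\Z^\infty$. We also show that the quotient by graph manifolds has a $\Z^\infty$ summand, and that the least volume in a homology cobordism class can grow linearly under connected sum. The proofs refine the Chern--Simons filtration on instanton homology by the volumes of Galois conjugate representations.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how complicated a $3$-manifold must be in order to represent a given homology cobordism class. Closed oriented $3$-manifolds are \emph{homology cobordant} when they cobound a smooth $4$-manifold into which each includes by a homology isomorphism. The classes of integer homology spheres form a group $\HC$ under connected sum. Every class contains an irreducible manifold, by Livingston~\cite{Liv81}, and even a hyperbolic one, by Myers~\cite{Mye}.

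Simpler families do not suffice. Cochran and Tanner~\cite{CT} found $3$-manifolds that are not homology cobordant to any Seifert fibered space. Doig and Horn~\cite{DH} used the intersection ring to find one that is not homology cobordant to any tree graph manifold, and they left the case of general graph manifolds open. Among homology spheres, Hendricks, Hom, Stoffregen and Zemke~\cite{HHSZ} showed that the quotient of $\HC$ by Seifert fibered spaces is infinitely generated, and Nozaki, Sato and Taniguchi~\cite{NST} asked whether the subgroup $\Theta_G$ generated by graph manifolds is all of $\HC$. Mares, Nozaki and Taniguchi~\cite{MNT} recently proved that it is not. They showed that one hyperbolic manifold, the $1/2$ surgery on the mirror of $5_2$, has the least simplicial volume in its class. This gives a nonzero element of $\HC/\Theta_G$, of volume about $2.23$.

Write $\vol(Y)$ for the simplicial volume of $Y$, scaled to agree with hyperbolic volume. Graph manifolds have volume zero. For $V\geq 0$, let $\Theta_V\subset\HC$ be the subgroup generated by all homology spheres of volume at most $V$. It contains $\Theta_G$, and its elements are represented by connected sums with any number of summands. We show that it always has infinite corank.

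\begin{introA}
For every $V\geq0$ there are infinitely many hyperbolic homology spheres that are linearly independent in $\HC/\Theta_V$. In particular, not every closed $3$-manifold is homology cobordant to a connected sum of manifolds each of volume at most $V$.
\end{introA}

For graph manifolds we can split off a summand. That $\HC$ itself has a $\Z^\infty$ summand is a theorem of Dai, Hom, Stoffregen and Truong~\cite{DHST}.

\begin{introB}
The group $\HC/\Theta_G$ has a direct summand isomorphic to $\Z^\infty=\bigoplus_{i=1}^\infty\Z$.
\end{introB}

The least volume in a class is the seminorm studied in~\cite{MNT}. We show that it is unbounded, and that it grows at nearly the greatest possible rate along certain cyclic subgroups.

\begin{introC}
For all $V,\epsilon>0$ there is a hyperbolic homology sphere $Y$ with $\vol(Y)>V$ such that, for every $m\in\Z$, each $3$-manifold homology cobordant to $mY$ has volume at least $|m|(\vol(Y)-\epsilon)$.
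\end{introC}

The idea of combining the Chern--Simons filtration with volumes of Galois conjugate representations is due to Mares, Nozaki and Taniguchi~\cite{MNT}, who extend one distinguished representation across a homology cobordism. A volume bound obtained in that way says nothing against a long connected sum of small manifolds. We instead build the volumes into the filtration of the instanton complex of Daemi and Scaduto~\cite{DS1}, which is multiplicative under connected sum. We then extract two invariants. The first is a relative of the invariant $r_0$ of~\cite{NST} and its singular analogues~\cite{DISST}. It is the length of a bar in a barcode, and for a connected sum this length must already occur in a single summand; torsion orders in knot Floer homology behave similarly~\cite{JMZ}. The second is an additive piecewise linear function, modeled on the invariant $\Upsilon$ of Ozsv\'ath, Stipsicz and Szab\'o~\cite{OSS} in the form given by Livingston~\cite{Liv17}. To evaluate these invariants we use equidistribution of points of small height, so that we never need to identify the representation which the Floer theory selects.

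Two questions remain. We do not know whether $\HC/\Theta_V$ has a $\Z$ summand for all $V$, or whether Theorem~\ref{thm:main} survives if the bound is imposed only on each hyperbolic piece of the torus decomposition. Unlike the ring obstruction of~\cite{DH}, our results are necessarily smooth, since every homology sphere is topologically homology cobordant to $S^3$~\cite{Fre}.

\subsection*{Organization}
Section~\ref{sec:defs} fixes conventions and defines volume vectors and filtered complexes. Section~\ref{sec:complex} attaches a filtered complex to each homology sphere, and Section~\ref{sec:invariants} derives the two invariants from it. Section~\ref{sec:examples} studies surgeries on two-bridge knots, which we use in Section~\ref{sec:applications} to prove the three theorems.

\section{Definitions}\label{sec:defs}

All manifolds are smooth and oriented, and homology spheres are integral. A cobordism $W$ from $Y$ to $Y'$ has boundary $-Y\sqcup Y'$. We call it \emph{negative definite} if $H_1(W;\Z)=0$ and $b^+(W)=0$. A homology cobordism between homology spheres is negative definite in both directions.

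We put $\vol(Y)=v_3\|Y\|$, where $\|Y\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron. This number is independent of orientation, vanishes on graph manifolds, and equals the volume of a hyperbolic manifold~\cite{Gro,Thu}.

\subsection{Volume vectors}

A representation $\rho\colon\pi_1(Y)\to SL_2(\C)$ has a volume $\vol(Y,\rho)$: pull back the volume form of $\mathbb H^3$ by an equivariant map $\widetilde Y\to\mathbb H^3$ and integrate over $Y$. It is invariant under conjugation, is constant on connected components of $\Hom(\pi_1(Y),SL_2(\C))$, and satisfies $|\vol(Y,\rho)|\leq\vol(Y)$~\cite{Rez,BCG}. By Stokes' theorem, if a representation is defined on a cobordism, then its total volumes on the incoming and outgoing ends agree.

\begin{defn}
Let $A$ be the real vector space of bounded functions on the group $\Aut(\C)$ of field automorphisms, with the supremum norm. The \emph{volume vector} of $\rho\colon\pi_1(Y)\to SU(2)$ is the element $\beta(\rho)\in A$ given by
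\[\beta(\rho)(\sigma)=\vol(Y,\sigma\circ\rho).\]
\end{defn}

\begin{lem}\label{lem:beta}
The volume vector vanishes on the trivial representation, satisfies $\|\beta(\rho)\|\leq\vol(Y)$, and is constant on components of $\Hom(\pi_1(Y),SU(2))$. For a representation defined on a cobordism, the total volume vectors of the incoming and outgoing ends agree.
\end{lem}

\begin{proof}
Only the constancy needs comment. The variety $\Hom(\pi_1(Y),SL_2(\C))$ is defined over $\Q$, so each $\sigma$ acts on it by a Zariski homeomorphism. Its Zariski and classical connected components coincide, so $\sigma$ permutes them. Each component of $\Hom(\pi_1(Y),SU(2))$ lies in one of them.
\end{proof}

Make $A$ into a totally ordered real vector space in any way, for instance lexicographically with respect to a basis. Order
\[\Lambda=\R\oplus A\]
lexicographically, with the real coordinate first. We regard $\R$ as a subspace of $\Lambda$, and we write $s_A$ for the second coordinate of $s\in\Lambda$.

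\subsection{Filtered complexes}

Let $\Bbbk=\Q(T)$ and $R=\Bbbk[U^{\pm1}]$, graded with $\deg U=4$. The following is a variant of the $\mathcal S$-complexes of~\cite{DS1}.

\begin{defn}
A \emph{filtered complex} is a $\Z$-graded free $R$-module $C$ with the following structure.
\begin{enumerate}
\item There is a finite homogeneous basis containing an element $\theta$ of degree $0$. The elements $U^je$, for $e$ in the basis, are called \emph{generators}.
\item Each generator has a \emph{level} $\lambda(e)\in\Lambda$, with $\lambda(Ue)=\lambda(e)+1$ and $\lambda(\theta)=0$. The level of a chain is the largest level of a generator occurring in it, and $\lambda(0)=-\infty$.
\item There are $R$-linear maps $d$ and $\chi$, of degrees $-1$ and $1$, with $d^2=\chi^2=d\chi+\chi d=0$. The map $d$ does not raise levels, and $\chi$ sends each generator to a combination of generators of the same level.
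\item We have $\chi\theta=0$. The $R$-span of the other basis elements is preserved by $\chi$ and is $\chi$-acyclic.
\end{enumerate}
A chain is \emph{special} if it lies in $\theta+\chi(C_{-1})$. A \emph{local map} is an $R$-linear map of degree $0$ that commutes with $d$ and $\chi$, does not raise levels, and sends $\theta$ to a special chain. Two complexes are \emph{locally equivalent} if there are local maps in both directions.
\end{defn}

Each $C_j$ is finite-dimensional over $\Bbbk$, and $\theta$ occurs in every special chain. The tensor product over $R$ of two filtered complexes is a filtered complex: levels add, $d$ and $\chi$ obey the Leibniz rule, and the distinguished element is $\theta\otimes\theta$. Local maps and tensor products preserve special chains, and a tensor product of local maps is local.

\begin{defn}
A filtered complex is \emph{positive} if it contains a chain $a$ of degree $1$ such that $\lambda(a)<\frac14$ and $da$ is special of level $0$.
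\end{defn}

The target of a local map from a positive complex is positive.

\section{Instanton complexes of homology spheres}\label{sec:complex}

The aim of this section is to prove the following theorem and to examine the Poincar\'e sphere.

\begin{thm}\label{thm:complex}
To each homology sphere $Y$ one can assign a filtered complex $C(Y)$ with these properties.
\begin{enumerate}
\item If $e$ is a generator not of the form $U^j\theta$, then $\lambda(e)_A=\beta(\rho)$ for a nontrivial representation $\rho\colon\pi_1(Y)\to SU(2)$.
\item A negative definite cobordism from $Y$ to $Y'$ gives a local map $C(Y)\to C(Y')$.
\item The complexes $C(Y\#Y')$ and $C(Y)\otimes C(Y')$ are locally equivalent.
\end{enumerate}
\end{thm}

\subsection{The construction of Daemi and Scaduto}

Let $O\subset Y$ be an unknot in a small ball. We apply the singular instanton theory of~\cite{DS1}, which is built on~\cite{KM}, to the pair $(Y,O)$. We use their local coefficients over $\Z[U^{\pm1},T^{\pm1}]$, extended to $R$. We need the following from \cite[Sections 3, 6 and 7]{DS1}.

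\begin{enumerate}
\item[(I1)] An orbifold metric and a generic small holonomy perturbation determine a $\Z$-graded complex $C=N\oplus\chi N\oplus R\theta$, with differential
\[\begin{pmatrix}d_N&0&0\\ v&-d_N&\delta_2\\ \delta_1&0&0\end{pmatrix}.\]
Here $\theta$ is the reducible flat connection, which is nondegenerate. A $\Bbbk$-basis of $N$ consists of the irreducible perturbed flat connections, each with a real lift $\CS$ of its Chern--Simons invariant. The lift is twice the topological energy of a path to $\theta$, and the degree is the index of that path. Multiplication by $U$ raises $\CS$ by $1$ and the degree by $4$.
\item[(I2)] Let $(W,S)$ be a cobordism of pairs such that $H_1(W;\Z)=0$, the class of $S$ is zero, and the double cover branched over $S$ is negative definite. Then $(W,S)$ induces a morphism: an $R$-linear chain map of degree $0$ that commutes with $\chi$ and sends $\theta$ to a special chain.
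\item[(I3)] The pair-of-pants cobordism from $(Y,O)\sqcup(Y',O)$ to $(Y\#Y',O)$ and its reverse induce morphisms between the tensor product of the two complexes and the complex of the connected sum.
\item[(I4)] The matrix entries of these differentials and morphisms count perturbed instantons, possibly broken and possibly subject to holonomy conditions, on the relevant cobordism with cylindrical ends. The limits of such an instanton are the connections underlying the two generators, and twice its topological energy is the difference of their $\CS$ values. All perturbations may be taken arbitrarily small.
\end{enumerate}

Given a negative definite cobordism $W$, we take $S=[0,1]\times O$ inside a neighborhood $[0,1]\times B^3$ of an arc joining the two ends. The branched double cover consists of two copies of the complement of this neighborhood, glued along $[0,1]\times S^2$. So (I2) applies. In this case, and also in (I3), the surface lies in a regular neighborhood of a properly embedded tree. Deleting that neighborhood does not change $\pi_1(W)$, so a flat singular connection on $(W,S)$ determines a representation $\pi_1(W)\to SU(2)$.

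\subsection{Levels}

The complement of $O$ has fundamental group $\pi_1(Y)*\Z$. Hence the flat singular connections on $(Y,O)$, up to gauge, form the compact space
\[\mathcal R(Y)=\Hom(\pi_1(Y),SU(2))/U(1).\]
It has finitely many components, one of which is $\{\theta\}$. The Chern--Simons invariant modulo $\Z$ and the volume vector are constant on each component.

When the perturbation is small, each irreducible perturbed flat connection is close to exactly one component. That component is not $\{\theta\}$, because $\theta$ is nondegenerate. For a basis element $a$ of $N$, choose $\rho$ in the corresponding component, and let $c$ be the lift of the Chern--Simons invariant of $\rho$ that is nearest to $\CS(a)$. We define
\[\lambda(a)=\lambda(\chi a)=(c,\beta(\rho)),\qquad\lambda(U^j\theta)=j.\]

\begin{lem}\label{lem:levels}
Fix a cylinder or one of the cobordisms above, with a metric. If all perturbations are small enough, then for every instanton as in \textup{(I4)} the total level of the incoming limits is at least the total level of the outgoing limits.
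\end{lem}

\begin{proof}
Suppose not. Then there are perturbations tending to zero and instantons $\nabla_i$ for which the incoming level minus the outgoing level is $(r_i,\gamma_i)<0$. The numbers $r_i$ are at most $0$ and lie in a fixed discrete subset of $\R$. Twice the topological energy of $\nabla_i$ is $r_i+o(1)$.

The perturbation terms in the equation tend to zero uniformly, and so does $F^+(\nabla_i)$. The topological energy on the compact part of the cobordism is therefore at least $-o(1)$. On each end, $\nabla_i$ is a downward gradient line of a function uniformly within $o(1)$ of $\CS$. So the topological energy on any finite or infinite subcylinder is also at least $-o(1)$. It follows that $r_i=0$ for large $i$. It also follows that the topological energy is $o(1)$ on the compact part and, uniformly, on all subcylinders of length one. Since $F^+(\nabla_i)\to0$, the curvature tends to zero in $L^2$ on each of these regions.

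Now apply Uhlenbeck compactness. The restriction of $\nabla_i$ to any slice of an end $Y$ lies within $o(1)$ of $\mathcal R(Y)$, uniformly, in the $L^2$ distance on gauge orbits. The components of $\mathcal R(Y)$ are at positive distance from one another. By continuity, all slices of one end stay near a single component, namely the one used to define the level of the limit on that end.

Pass to a subsequence for which these components do not depend on $i$ and $\nabla_i$ converges on the compact part. The limit is flat, and its boundary values lie in these components. It gives a representation of $\pi_1(W)$, so $\gamma_i=0$ by Lemma~\ref{lem:beta}. Thus $(r_i,\gamma_i)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Fix a metric on each $(Y,O)$. By (I4) and Lemma~\ref{lem:levels} for the cylinder, every sufficiently small generic perturbation gives a filtered complex. By the lemma for the product cobordism, any two of these are locally equivalent. Let $C(Y)$ be one of them. Property (1) holds by construction. For (2) and (3), choose perturbations small enough that the lemma applies to the cobordism in question. The morphisms of (I2) and (I3) are then local maps, and we compose them with the local equivalences just described.
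\end{proof}

\subsection{The Poincar\'e sphere}

Let $P=\Sigma(2,3,5)$, oriented as $-1$ surgery on the left-handed trefoil.

\begin{prop}\label{prop:poincare}
The complex $C(P)$ is positive.
\end{prop}

\begin{proof}
There are two irreducible flat $SU(2)$ connections on $P$, both nondegenerate. They are joined to the trivial connection by paths whose index $\mu$ and topological energy $\kappa$ are
\[(\mu,\kappa)=(1,\tfrac1{120})\quad\text{and}\quad(5,\tfrac{49}{120});\]
see~\cite{FS} and \cite[Section 3]{Dae}. Each of them gives a Morse--Bott $2$-sphere in $\mathcal R(P)$.

Let $\nu$ be the index of a singular path of energy $\kappa$ from a point of this sphere to $\theta$, using exponentially decaying weights. We claim that $\nu=\mu$. Consider $[0,1]\times P$ with a trivial disk bounding the outgoing copy of $O$. For a flat singular connection on this pair, Mayer--Vietoris shows that $H^2$ with adjoint coefficients vanishes and that $H^1$ injects into the cohomology of the outgoing end. The index is therefore $0$ for an irreducible flat connection and $-1$ for the reducible one. Under gluing along a flat limit, indices add, together with the number $h^0+h^1$ of that limit. We can pass from the irreducible connection on $P$ to $\theta$ on $(P,O)$, with energy $\kappa$, by placing the disk either first or last. Comparing the two indices gives
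\[0+2+\nu=\mu+3-1,\]
which proves the claim.

After a small perturbation, the critical points near the sphere have degree $\mu$, $\mu+1$ or $\mu+2$. Volume vectors vanish, since $\vol(P)=0$. So for each generator of $N$ there is a $j\in\Z$ such that
\[
\begin{array}{lll}
\text{either}&\deg\in\{1,2,3\}+4j,&\lambda=\tfrac1{60}+j,\\[2pt]
\text{or}&\deg\in\{5,6,7\}+4j,&\lambda=\tfrac{49}{60}+j.
\end{array}
\]
In particular, chains in $N_1$ have level at most $\frac1{60}$, and chains in $N_{-1}$ have negative level.

By \cite[Theorem 7]{DS2}, the singular Fr\o yshov invariant of $(Y,O)$ over $\Z[U^{\pm1},T^{\pm1}]$ is $4h(Y)$, where $h$ is Fr\o yshov's invariant of $Y$. Since $h(P)=1$, it is positive for $(P,O)$. This implies that $\delta_1$ is nonzero on some $d_N$-cycle~\cite[Section 4]{DS1}. Taking a homogeneous part and rescaling, we obtain $a\in N_1$ with $d_Na=0$ and $\delta_1a=1$. Then $da=\theta+\chi(va)$ with $va\in N_{-1}$. Thus $da$ is special of level $0$, and $\lambda(a)\leq\frac1{60}$.
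\end{proof}

\section{The invariants}\label{sec:invariants}

Apart from Theorem~\ref{thm:homs}, this section is pure algebra.

\subsection{The bar that ends at $\theta$}

A homogeneous $R$-basis of $C$ is \emph{orthogonal} if the level of every $\Bbbk$-linear combination of its $U$-translates is the largest level of a term. A \emph{bar basis} is an orthogonal basis consisting of pairs $a,b$ with $da=b$, together with some unpaired cycles. Its \emph{lengths} are the differences $\lambda(a)-\lambda(b)$ over its pairs. Each length is a difference of the levels of two generators. The next lemma is standard; compare~\cite{Bar,UZ}.

\begin{lem}\label{lem:bars}
Every filtered complex has a bar basis. Given bar bases of $C$ and $C'$, there is a bar basis of $C\otimes C'$ each of whose lengths is a length of one of the two given bases.
\end{lem}

\begin{proof}
The space $dC_j$ has one finite filtration as a subspace of $C_{j-1}$ and another as a quotient of $C_j$. Choose a basis adapted to both. Lift each of its elements $b$ to a chain $a\in C_j$ of least level, and extend the elements $b$ to an orthogonal basis of the cycles in $C_{j-1}$. Doing this for $j=1,\dots,4$ gives a bar basis.

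The product of two orthogonal bases is orthogonal. Two unpaired cycles give an unpaired cycle, and a pair tensored with an unpaired cycle gives a pair of the same length. Finally, take pairs $a,b$ and $a',b'$ of lengths $r\leq r'$. In the product basis replace $b\otimes a'$ by $d(a\otimes a')=b\otimes a'\pm a\otimes b'$. This keeps the basis orthogonal, because $\lambda(a\otimes b')\leq\lambda(b\otimes a')$. We obtain the pairs $a\otimes a',\,d(a\otimes a')$ and $a\otimes b',\,b\otimes b'$, both of length $r$. The case $r'\leq r$ is symmetric.
\end{proof}

\begin{defn}
Let $\ell(C)$ be the least level of a chain $a\in C_1$ for which there is a special chain $z$ with $\lambda(z)=0$ and $\lambda(da-z)<0$. If there is no such $a$, put $\ell(C)=\infty$.
\end{defn}

A local map $C\to C'$ gives $\ell(C')\leq\ell(C)$, so $\ell$ is an invariant of local equivalence. It is finite for positive complexes. When finite, it is the level of a generator of degree $1$.

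\begin{lem}\label{lem:ell}
Suppose that $\ell(C)$ is finite.
\begin{enumerate}
\item Every bar basis of $C$ has $\ell(C)$ among its lengths.
\item We have $\ell(C^{\otimes m})=\ell(C)$ for all $m\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be the space of degree $0$ chains of level at most $0$, modulo those of negative level. The special chains of level $0$ give an affine subspace $\Xi\subset E$, which does not contain $0$. Let $B_r\subset E$ consist of the classes of those boundaries $da$ with $\lambda(a)\leq r$ and $\lambda(da)\leq0$. Then $\ell(C)$ is the least $r$ for which $B_r$ meets $\Xi$.

Fix a bar basis. The $U$-translates of its elements that have degree $0$ and level $0$ form a basis of $E$. The subspace $B_r$ is spanned by those of them that are the lower element $b$ of a pair of length at most $r$. So $B_r$ grows only when $r$ reaches a length, which proves (1).

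For (2), let $a$ and $z$ realize $\ell(C)$, and put $y=da$. Then $d(a\otimes y^{\otimes(m-1)})=y^{\otimes m}$, which differs from the special chain $z^{\otimes m}$ by a chain of negative level. Hence $\ell(C^{\otimes m})\leq\ell(C)$.

Suppose that $r=\ell(C^{\otimes m})<\ell(C)$. As $B_r$ misses $\Xi$, some linear functional on $E$ is $0$ on $B_r$ and $1$ on $\Xi$. Use it to define an $R$-linear map $\zeta\colon C\to R$ of degree $0$, which is zero on those elements of the bar basis that have no translate of degree $0$ and level $0$. Give $U^j\in R$ level $j$. Then $\zeta(\theta)=1$, and for every nonzero homogeneous chain $c$,
\begin{equation}\label{eq:zeta}
\lambda(\zeta c)\leq\lambda(c),\qquad\lambda(\zeta dc)<\lambda(c)-r,\qquad\lambda(\zeta\chi c)<\lambda(c).
\end{equation}
Indeed, by $R$-linearity we may assume that $c$ has degree $0$, $1$ and $-1$ in the three cases. The first inequality is clear. If $\zeta dc\neq0$, then $c$ involves the upper element of a pair whose lower element has level $0$ and whose length exceeds $r$, so $\lambda(c)>r$. If $c$ has degree $-1$ and $\lambda(c)\leq0$, then $\theta$ and $\theta+\chi c$ both represent points of $\Xi$, so $\zeta\chi c=0$.

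By the Leibniz rule, $\zeta^{\otimes m}$ also satisfies \eqref{eq:zeta}. Let $a'$ and $z'$ realize $\ell(C^{\otimes m})$. Since $\chi$ is homogeneous for the level, we can write $z'=\theta+\chi c$ with $\lambda(c)\leq0$. An element of $R$ of degree $0$ and negative level is zero. So \eqref{eq:zeta} shows that $\zeta^{\otimes m}$ is $1$ on $z'$ but vanishes on both $da'$ and $da'-z'$. This is a contradiction.
\end{proof}

\subsection{An Upsilon function}

Let $\F=\Bbbk((U^{-1}))$ and $\overline C=C\otimes_R\F$. Elements of $\overline C$ are series $\sum c_j$ with $c_j\in C_j$ and $c_j=0$ for large $j$. The operator $D=d+\chi$ squares to zero and exchanges the even and odd parts. Call an even $D$-cycle \emph{normalized} if it is homologous to a cycle whose term of highest degree is special. Local maps and tensor products preserve normalized cycles.

\begin{lem}\label{lem:normalized}
There is a cycle $z_0=\theta+c_{-2}+c_{-4}+\cdots$. The normalized cycles are the cycles homologous to $fz_0$ for some $f\in1+U^{-1}\Bbbk[[U^{-1}]]$. Every normalized cycle either has a term of positive degree or has a special term in degree $0$.
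\end{lem}

\begin{proof}
The homology of $\chi$ is $R\theta$, which is zero in odd degrees. Starting from $c_0=\theta$, we can therefore solve $\chi c_{j-2}=-dc_j$ inductively, since the right side is $\chi$-closed. This gives $z_0$.

The top term of an even cycle is $\chi$-closed, so it has the form $sU^j\theta+\chi b$ with $s\in\Bbbk$. Subtracting $sU^jz_0+Db$ lowers the top degree. Repeating this gives the second statement.

For the third, it is enough to show that if an even boundary $Dy$ has no term of positive degree, then its degree $0$ term lies in the image of $\chi$. If the top term of $y$ has positive degree, then it is $\chi$-closed and of odd degree, so it equals some $\chi w$. Replace $y$ by $y-Dw$. After finitely many steps $y$ has only terms of negative degree, and then the degree $0$ term of $Dy$ is $\chi y_{-1}$.
\end{proof}

Let $J=\{t\in\Lambda: t<\frac12\}$. For $t\in J$, give each generator the \emph{weight}
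\[w_t(e)=\lambda(e)-\tfrac12\deg(e)\,t.\]
Multiplication by $U$ raises weights by $1-2t>0$. Hence each nonzero $x\in\overline C$ has a largest weight $w_t(x)$ among its generators. For $f\in\F$ we have $w_t(fx)=w_t(f)+w_t(x)$, where $w_t(f)=(1-2t)\deg_Uf$.

\begin{defn}
For $t\in J$, put $\Upsilon_C(t)=\min\{w_t(z): z\text{ is a normalized cycle}\}$.
\end{defn}

\begin{lem}\label{lem:upsilon}
The minimum exists, and $\Upsilon_C$ has the following properties.
\begin{enumerate}
\item Finitely many points divide $J$ into intervals such that on each one, endpoints included, $\Upsilon_C(t)=w_t(e)$ for a fixed generator $e$ of even degree.
\item A local map $C\to C'$ gives $\Upsilon_{C'}\leq\Upsilon_C$.
\item $\Upsilon_{C\otimes C'}=\Upsilon_C+\Upsilon_{C'}$.
\item $\Upsilon_C(t)=0$ when the real coordinate of $t$ is sufficiently negative.
\item If $C$ is positive, then $\Upsilon_C(\frac14)<0$.
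\end{enumerate}
\end{lem}

\begin{proof}
Use the basis of $C$ to identify the even part of $\overline C$ with $\F^n$, and let $B\subset\F^n$ be the subspace of boundaries. For each set $I$ of coordinates with $\F^n=B\oplus\F^I$, let $p_I$ be the projection to $\F^I$ along $B$.

For each $t$, some $p_I$ does not raise $w_t$. To see this, take a nonzero $b\in B$ and a coordinate in which its weight is attained. Clearing that coordinate by subtracting multiples of $b$ does not raise weights, and we continue by induction on $\dim B$. For this $I$, the cycle $p_Iz_0$ has the least weight in its homology class. The factors $f$ in Lemma~\ref{lem:normalized} have weight $0$. So the minimum exists and
\[\Upsilon_C(t)=\min_I w_t(p_Iz_0).\]
Each $w_t(p_Iz_0)$ is the maximum of finitely many affine functions $t\mapsto w_t(e)$, taken over a set of generators that does not depend on $t$. Two such functions either differ by a constant or cross at one point of $\Lambda$. Between consecutive crossings their order is fixed, which proves (1). Property (2) holds because local maps do not raise weights.

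For (3), tensoring two minimizing cycles gives the inequality $\leq$. For the reverse, fix $t$ and $I$ as above, and let $i$ be a coordinate in which the weight of $p_Iz_0$ is attained. Define
\[\xi(x)=(p_Ix)_i/(p_Iz_0)_i\in\F\]
on the even part, and put $\xi=0$ on the odd part. Then $\xi$ kills boundaries, $\xi(z_0)=1$, and $w_t(\xi x)\leq w_t(x)-\Upsilon_C(t)$. Define $\xi'$ in the same way for $C'$. The functional $\xi\otimes\xi'$ kills boundaries and lowers weights by at least $\Upsilon_C(t)+\Upsilon_{C'}(t)$. It sends $z_0\otimes z_0'$ to $1$, so by Lemma~\ref{lem:normalized} it sends every normalized cycle to an element of weight $0$. This gives the inequality $\geq$.

For (4), note that $\lambda(e)-\frac14\deg(e)$ takes finitely many values. When $t$ is very negative, the weight of every generator of nonzero degree therefore has the sign of its degree. Then $w_t(z_0)=0$, and every normalized cycle has weight at least $0$ by Lemma~\ref{lem:normalized}.

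For (5), let $a$ be the chain in the definition of positivity. The special chain $da$ is a normalized cycle, and it is homologous to $-\chi a$. The latter has degree $2$, so its weight at $t=\frac14$ is at most $\lambda(a)-\frac14<0$.
\end{proof}

As in~\cite{OSS}, the changes of slope give integer-valued homomorphisms.

\begin{thm}\label{thm:homs}
For each $t\in J$ there are homomorphisms $\varphi_t\colon\HC\to\Z$ and $\beta_t\colon\HC\to A$ with the following properties.
\begin{enumerate}
\item For each $Y$, only finitely many $\varphi_t(Y)$ are nonzero.
\item $\|\beta_t(Y)\|\leq\vol(Y)$.
\item If $\vol(Y)=0$ and $t_A\neq0$, then $\varphi_t(Y)=0$.
\item If $C(Y)$ is positive, then there are $t\in J$ and a nontrivial representation $\rho\colon\pi_1(Y)\to SU(2)$ such that $\varphi_t(Y)\neq0$ and
\[\beta_t(Y)=\beta(\rho)=\varphi_t(Y)\,t_A.\]
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{thm:complex} and Lemma~\ref{lem:upsilon}, the function $\Upsilon_{C(Y)}$ depends only on the class of $Y$ and is additive. Just to the right and just to the left of $t$ it agrees with affine functions
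\[s\longmapsto u^+-k^+s\qquad\text{and}\qquad s\longmapsto u^--k^-s,\]
where $u^\pm$ are levels of generators and $k^\pm\in\Z$. These coefficients are unique, because $J$ is densely ordered without endpoints. Hence they are additive. Put
\[\varphi_t(Y)=k^+-k^-,\qquad\beta_t(Y)=u^+_A.\]
Property (1) is Lemma~\ref{lem:upsilon}(1), and (2) follows from Lemma~\ref{lem:beta} and Theorem~\ref{thm:complex}(1). The two affine functions agree at $t$, so $u^+-u^-=\varphi_t(Y)\,t$. If $\vol(Y)=0$, then all levels are real, and (3) follows.

For (4), the function $\Upsilon_{C(Y)}$ vanishes far to the left but does not vanish identically. Let $t$ be the first point at which its slope changes. Then $u^-=0$, $k^-=0$ and $k^+\neq0$. Moreover $u^+=\lambda(e)=k^+t$ for a generator $e$ of degree $2k^+$. If $e$ were $U^j\theta$, this would read $j=2jt$ with $j\neq0$, contrary to $t<\frac12$. So Theorem~\ref{thm:complex}(1) provides $\rho$.
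\end{proof}

\section{Examples: surgeries on two-bridge knots}\label{sec:examples}

We need homology spheres whose complexes are positive and whose nontrivial $SU(2)$ representations have large volume vectors. For a hyperbolic knot $K$, write $\vol(K)$ for the volume of its complement.

\begin{exam}\label{ex:knots}
Let $K(c_1,\dots,c_{2g})$ be the boundary of a linear plumbing of $2g$ unknotted annuli, where the $i$th annulus has $c_i$ right-handed full twists. This is the two-bridge knot with fraction
\[p/q=2c_1-\cfrac{1}{2c_2-\cfrac{1}{\ddots-\cfrac{1}{2c_{2g}}}},\]
and its determinant is $p$. Both $K(1,1)$ and $K(1,1,0,\dots,0)$ are the left-handed trefoil.

Take $c_1=\dots=c_{2g-1}=2$ and $c_{2g}=c\geq2$. Then $p=2cp'-p''$, where $p'$ and $p''$ are the numerators of the two preceding convergents. These are coprime and $p''$ is odd, so Dirichlet's theorem lets us choose $c$ so that $p$ is prime. Call the resulting knot $K_g$.

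The regular continued fraction of $p/q$ is $[3,1,2,1,\dots,2,1,2c-1]$, of length $4g-1$. So $K_g$ has a reduced alternating diagram with $4g-1$ twist regions. It is therefore hyperbolic, and its volume is bounded below by an increasing linear function of $g$~\cite[Appendix B]{GF}. In particular, $\vol(K_g)\to\infty$.
\end{exam}

\begin{lem}\label{lem:positive}
For all $g,n\geq1$, the complex $C(S^3_{-1/n}(K_g))$ is positive.
\end{lem}

\begin{proof}
Surgery with framing $-1$ on a small circle around the $i$th annulus raises $c_i$ by one. This circle has linking number zero with the knot. Also, $-1/n$ surgery on a knot is the same as $-1$ surgery on each of $n$ zero-framed parallel copies. So $S^3_{-1/n}(K_g)$ is surgery on a link with linking matrix $-\mathrm{Id}$, one of whose components is the left-handed trefoil $K(1,1,0,\dots,0)$. The other components describe a negative definite cobordism from $P$ to $S^3_{-1/n}(K_g)$. Now apply Proposition~\ref{prop:poincare} and Theorem~\ref{thm:complex}(2).
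\end{proof}

To estimate volume vectors we use heights, which have been applied to Dehn filling by Jeon~\cite{Jeo}. Write $\mathrm{ht}$ for the absolute logarithmic Weil height. We need the following case of Yuan's equidistribution theorem \cite[Theorem 3.1]{Yua}. It is obtained by applying that theorem to the pullback by $f$ of $\mathcal O(1)$ with its canonical metric, for which the curve has height zero.

\begin{thm}[Yuan]\label{thm:yuan}
Let $Z$ be a smooth, projective, geometrically irreducible curve over a number field $\mathbb K\subset\C$, and let $f$ be a nonconstant rational function on $Z$. Let $x_j$ be a sequence of algebraic points in which no point occurs infinitely often, and suppose that $\mathrm{ht}(f(x_j))\to0$. Then the Galois orbits of the $x_j$ over $\mathbb K$ become equidistributed in $Z(\C)$ for the normalized pullback by $f$ of Haar measure on the unit circle.
\end{thm}

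The support of this measure is the whole set $\{|f|=1\}$. So every point of that set is a limit of Galois conjugates of the $x_j$.

\begin{prop}\label{prop:large}
Let $K$ be a hyperbolic two-bridge knot of prime determinant $p$, and let $Y_j=S^3_{-1/j!}(K)$. For any nontrivial representations $\rho_j\colon\pi_1(Y_j)\to SU(2)$,
\[\lim_{j\to\infty}\|\beta(\rho_j)\|=\vol(K).\]
For large $j$, the manifold $Y_j$ is hyperbolic and $\|\beta(\rho_j)\|\leq\vol(Y_j)<\vol(K)$.
\end{prop}

\begin{proof}
The last sentence follows from Lemma~\ref{lem:beta} and Thurston's theorems on Dehn filling \cite[5.8.2 and 6.5.6]{Thu}. It remains to find Galois conjugates of the $\rho_j$ whose volumes tend to $\vol(K)$ in absolute value.

\emph{Step 1: the curve of representations.}
The knot group is generated by two meridians $\mu_1,\mu_2$. By Riley~\cite{Ril}, there is a polynomial $\Phi\in\Z[M^{\pm1},y]$, monic of degree $(p-1)/2$ in $y$, with the following property. The assignment
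\[\mu_1\mapsto\begin{pmatrix}M&1\\0&M^{-1}\end{pmatrix},\qquad\mu_2\mapsto\begin{pmatrix}M&0\\-y&M^{-1}\end{pmatrix}\]
is a representation exactly when $\Phi(M,y)=0$, and every irreducible $SL_2(\C)$ representation is conjugate to one of this form. Let $X$ be the curve $\Phi=0$.

The curve $X$ is irreducible over $\Q$; this is known (compare~\cite{LT}), and we recall the reason. The trace of $\mu_1\mu_2^{-1}$ is $2+y$. There is a binary dihedral representation with $M=i$ in which this trace is $2\cos(2\pi/p)$. As $p$ is an odd prime, this number has degree $(p-1)/2$ over $\Q(i)$. Thus $\Phi(i,y)$ is irreducible over $\Q(i)$, and so the monic polynomial $\Phi$ is irreducible over $\Q$.

The longitude that commutes with $\mu_1$ maps to an upper triangular matrix. Its upper left entry $L$ is a regular function on $X$, defined over $\Q$. Let $x_0\in X$ be a lift of the holonomy of the complete hyperbolic structure, and let $X_0$ be a geometric component of $X$ through $x_0$. Near $x_0$ write $M^2=e^u$ and $L^2=e^v$, with $u(x_0)=v(x_0)=0$. The function $M$ is nonconstant on $X_0$, since $\Phi$ is monic in $y$. At $x_0$ the ratio $v/u$ tends to the cusp shape, which is not real~\cite{NZ}. Hence $L$ is nonconstant on $X_0$, and no relation $M=L^n$ holds identically on $X$.

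\emph{Step 2: the points have small height.}
Put $n=j!$. The group $\pi_1(Y_j)$ is perfect, so $\rho_j$ is irreducible and gives a point $x_j\in X$. The surgery relation says that
\[M(x_j)=L(x_j)^n.\]
By Step 1 this equation has finitely many solutions on $X$, so $x_j$ is algebraic. Also $M(x_j)\neq\pm1$. Otherwise the unitary matrix $\rho_j(\mu_1)$ would be central, whereas $\mu_1$ normally generates the group. The geometric components of $X$ are Galois conjugate, so after replacing $x_j$ by a conjugate we may assume that $x_j\in X_0$.

Lift these points to the smooth projective model $Z$ of $X_0$. Since $L$ is nonconstant, $L^*\mathcal O(1)$ is ample on $Z$. So there is a constant $c$ with $\mathrm{ht}(M(x))\leq c\,(1+\mathrm{ht}(L(x)))$ for all algebraic points $x$. As $\mathrm{ht}(M(x_j))=n\,\mathrm{ht}(L(x_j))$, we get
\[\mathrm{ht}(L(x_j))\leq\frac{c}{n-c}\longrightarrow0.\]

No point $x$ occurs infinitely often among the $x_j$. If it did, then two of the surgery relations would show that $L(x)$ is a root of unity. Then $M(x)=L(x)^{j!}=1$ for large $j$, which we have excluded.

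\emph{Step 3: conjugates near the complete structure.}
We have $|L(x_0)|=1$. By Theorem~\ref{thm:yuan} with $f=L$, there are Galois conjugates $x_j'$ of $x_j$ with $x_j'\to x_0$. The representation at $x'_j$ is conjugate to $\sigma_j\circ\rho_j$ for some $\sigma_j\in\Aut(\C)$.

For large $j$, it is the holonomy of an incomplete hyperbolic structure on the knot complement, and the volumes of these structures tend to $\vol(K)$; see \cite[Chapters 4 and 5]{Thu} and~\cite{NZ}. At $x_j'$ the surgery relation gives $u-nv=2\pi ik$ for an integer $k$. We have $k\neq0$, because $u\neq0$ and $v/u\notin\R$. The completion of this structure is therefore a hyperbolic cone manifold with underlying space $Y_j$, whose cone angle along the core of the surgery is $2\pi|k|$.

Since this angle is a multiple of $2\pi$, the developing map extends to an equivariant map $\widetilde Y_j\to\mathbb H^3$, branched along the lifts of the core. Using this map to compute the volume of the representation, we see that $|\vol(Y_j,\sigma_j\circ\rho_j)|$ is the volume of the cone manifold. This tends to $\vol(K)$, as required.
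\end{proof}

\section{Applications: manifolds which are not homology cobordant to sums of manifolds of bounded volume}\label{sec:applications}

We can now prove the results stated in the introduction.

\begin{thm}\label{thm:main}
For every $V\geq0$ there are infinitely many hyperbolic homology spheres that are linearly independent in $\HC/\Theta_V$. In particular, not every closed $3$-manifold is homology cobordant to a connected sum of manifolds each of volume at most $V$.
\end{thm}

The obstruction behind this theorem does not depend on the number of summands. Write $\ell(Y)=\ell(C(Y))$.

\begin{prop}\label{prop:obstruction}
If $\ell(Y)$ is finite and $\|\ell(Y)_A\|>2V$, then $Y$ has infinite order in $\HC/\Theta_V$.
\end{prop}

\begin{proof}
Suppose that $mY\in\Theta_V$ for some $m\geq1$. Then $mY$ is homology cobordant to a sum $Z_1\#\cdots\#Z_r$ of homology spheres with $\vol(Z_i)\leq V$. By Theorem~\ref{thm:complex} and Lemma~\ref{lem:ell}(2),
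\[\ell(Y)=\ell\big(C(Y)^{\otimes m}\big)=\ell\big(C(Z_1)\otimes\cdots\otimes C(Z_r)\big).\]
By Lemmas~\ref{lem:bars} and~\ref{lem:ell}(1), this is a length of a bar basis of a single $C(Z_i)$. It is therefore a difference of the levels of two generators of $C(Z_i)$. So $\ell(Y)_A=\beta(\rho)-\beta(\rho')$ for two representations $\rho,\rho'$ of $\pi_1(Z_i)$, possibly trivial. Lemma~\ref{lem:beta} now gives $\|\ell(Y)_A\|\leq2V$, a contradiction.
\end{proof}

For the rest of the section, $K$ is one of the knots $K_g$ of Example~\ref{ex:knots}, and $Y_j=S^3_{-1/j!}(K)$. Each $C(Y_j)$ is positive by Lemma~\ref{lem:positive}.

\begin{thm}\label{thm:summand}
The group $\HC/\Theta_G$ has a direct summand isomorphic to $\Z^\infty$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:homs}(1) and (3), the maps $\varphi_t$ with $t_A\neq0$ combine to give a homomorphism
\[\varphi\colon\HC/\Theta_G\longrightarrow\bigoplus_{t\in J,\ t_A\neq0}\Z.\]
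Its image is a countable free abelian group, so it splits off as a direct summand. We must show that the image has infinite rank.

Apply Theorem~\ref{thm:homs}(4) to $Y_j$. We obtain $t_j\in J$ and a nontrivial $\rho_j$ such that $k_j=\varphi_{t_j}(Y_j)\neq0$ and $\beta(\rho_j)=k_j(t_j)_A$. By Proposition~\ref{prop:large}, the numbers $|k_j|\,\|(t_j)_A\|$ tend to $\vol(K)$ and are eventually strictly smaller than it. In particular, $(t_j)_A\neq0$ for large $j$. If the $t_j$ took only finitely many values, these numbers would lie in a closed discrete subset of $\R$, which is impossible. So infinitely many coordinates of $\varphi$ are nonzero, and its image is not finitely generated.
\end{proof}

\begin{thm}\label{thm:growth}
For all $V,\epsilon>0$ there is a hyperbolic homology sphere $Y$ with $\vol(Y)>V$ such that, for every $m\in\Z$, each $3$-manifold homology cobordant to $mY$ has volume at least $|m|(\vol(Y)-\epsilon)$.
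\end{thm}

\begin{proof}
Choose $K$ with $\vol(K)>V+\epsilon$, and take $t_j$ and $\rho_j$ as in the last proof. By Proposition~\ref{prop:large}, for large $j$ the manifold $Y=Y_j$ is hyperbolic and
\[\vol(K)-\epsilon<\|\beta_{t_j}(Y)\|\leq\vol(Y)<\vol(K).\]
In particular, $\vol(Y)>V$. If $Z$ is homology cobordant to $mY$, then Theorem~\ref{thm:homs}(2) gives
\[\vol(Z)\geq\|\beta_{t_j}(Z)\|=|m|\,\|\beta_{t_j}(Y)\|\geq|m|(\vol(Y)-\epsilon).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given any $V'\geq0$, choose $K$ with $\vol(K)>2V'$. Since $C(Y_j)$ is positive, $\ell(Y_j)$ is the level of a generator of degree $1$. Such a generator is not of the form $U^i\theta$, so $\ell(Y_j)_A=\beta(\rho_j)$ for a nontrivial $\rho_j$. By Propositions~\ref{prop:large} and~\ref{prop:obstruction}, for large $j$ the manifold $Y_j$ is hyperbolic and has infinite order in $\HC/\Theta_{V'}$.

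Now put $V_0=V$. Inductively, choose a hyperbolic homology sphere $H_i$ of infinite order in $\HC/\Theta_{V_{i-1}}$, and put $V_i=\max(V_{i-1},\vol(H_i))$. Suppose that $m_1H_1+\cdots+m_rH_r\in\Theta_V$. The subgroup $\Theta_{V_{r-1}}$ contains $\Theta_V$ and $H_1,\dots,H_{r-1}$, so it contains $m_rH_r$. Hence $m_r=0$, and by induction all $m_i$ vanish. Thus the $H_i$ are linearly independent in $\HC/\Theta_V$.

Finally, any connected sum that is homology cobordant to $H_1$ is a sum of homology spheres. Since $H_1\notin\Theta_V$, one of the summands has volume greater than $V$.
\end{proof}

\end{document}
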